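\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\smallbreak\noindent{\bf Proof.~}}
              {\unskip\nobreak\hfill$\square$\par\medbreak}
\newenvironment{proofof}[1]{\medbreak\noindent{\bf Proof of~#1.~}}
              {\unskip\nobreak\hfill$\square$\par\medbreak}
\def\bF{\mathbb{F}}
\def\bZ{\mathbb{Z}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\de{\delta}
\def\La{\Lambda}
\def\om{\omega}
\def\si{\sigma}
\def\Si{\Sigma}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\title{A finitely presented branch group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We construct a finitely presented branch group.  It is generated by a
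finite automaton, it is contracting and just-infinite, and it coincides
with its own wreath product with a finite simple group.  It can be chosen
to contain the Grigorchuk group, or any other given group generated by a
bounded automaton.
\end{abstract}

\section{Introduction}\label{intro}

The subject of this paper is the compatibility of two properties of a
group: acting on a rooted tree as a branch group, and having a finite
presentation.

A group of automorphisms of a rooted tree is a {\em branch group\/} if it is
transitive on each level and if, for each level, the elements supported
below a single vertex of that level generate a subgroup of finite index.
The basic example is the Grigorchuk group $\cG$.  Branch groups make up one
of the three classes into which just-infinite groups are divided \cite{G1}.
Their actions on the boundary of the tree are totally nonfree, and so are
reflected very precisely in the Schreier graphs of the orbits.  For $\cG$
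this was worked out by Vorobets \cite{V}.  To recognize a labeled graph as
a Schreier graph of a given group, one checks that every relator traces
only closed paths (see \cite[Section 4]{V}).  Finitely many of these local
rules suffice exactly when the group is finitely presented.

The group $\cG$ is not finitely presented.  Its defining relators are
obtained from finitely many words by iterating a substitution \cite{L}, and
each level of the tree contributes new ones.  Whether a branch group can be
finitely presented is a long-standing problem of Grigorchuk (see
\cite{BGS,G2}).  A related conjecture, usually attributed to Nekrashevych,
is that a finitely presented contracting group must be virtually nilpotent.
For many contracting groups, even the finitely presented covers are known
to contain free subgroups \cite{BGH}.  Two well-known finitely presented
groups contain $\cG$: an ascending HNN extension found by Grigorchuk, and
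the simple group of R\"over \cite{R}.  Neither is residually finite (see
\cite{SW} for the first).

We prove two theorems.  The first solves the problem and disproves the
conjecture.  The second shows that the new groups contain the classical
examples.  The terminology is recalled in Section \ref{tree}.

\begin{theorem}\label{main1}
There exist a finite alphabet $X$, a simple transitive group
$A\subset\Sym(X)$, and a group $G$ of automorphisms of the tree $X^*$,
generated by a finite automaton, such that
\begin{itemize}
\item[(i)]
$G$ is finitely presented, and its Dehn function is bounded by a
polynomial;
\item[(ii)]
$G=G\wr A$; the group $G$ is a just-infinite branch group, and each of its
nontrivial normal subgroups contains the stabilizer of a level;
\item[(iii)]
$G$ is contracting; hence it has no nonabelian free subgroups, and the
Schreier graphs of its orbits on the boundary of the tree have polynomial
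growth.
\end{itemize}
\end{theorem}

\begin{theorem}\label{main2}
Any group generated by a bounded automaton embeds into a group $G$ as in
Theorem \ref{main1}.  In particular, the Grigorchuk group is a subgroup of
a finitely presented, residually finite group without nonabelian free
subgroups.
\end{theorem}

It follows from (ii) that the direct power $G^{|X|-1}$ is an infinite
finitely presented group that contains its own direct square as a subgroup
of finite index.

We have to point out a conflict with the literature.  The main theorem of
Bartholdi \cite{B} gives presentations by iterated substitutions for a wide
class of contracting regular branch groups, and asserts in addition that no
group in the class is finitely presented.  Theorem \ref{main1} contradicts
this additional assertion, though not the existence of the presentations.
The usual argument against finite presentability lifts the wreath recursion
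to a finitely presented cover and observes that the kernels of its iterates
form a strictly increasing chain.  This requires the first kernel to be
nontrivial, as it is in the classical examples.  We construct a cover for
which it is trivial.

The idea is to have one relator $\om$ whose sections include $\om$ itself
as well as the relators that describe the branching at the root.  The
relation $\om=1$ then carries those relators down to every level.  The
difficulty is one of circularity.  The automaton has to store a table of
relators, while the relators have to describe the automaton, table
included.  We describe the automaton by short words that do not depend on
the table.  All the dependence is moved into the multiplication tables of
two finite groups, and these are carried down the tree by a separate
mechanism.

Finitely generated groups with $G\cong G\wr A$ go back to P.~M.~Neumann
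\cite{Ne}.  The self-reference is in the spirit of Kleene's recursion
theorem and of the fixed-point tile sets of Durand, Romashchenko and Shen
\cite{DRS}.  The separate mechanism just mentioned is modeled on the mother
groups of Bartholdi, Kaimanovich and Nekrashevych \cite{BKN}.

Sections \ref{wr}--\ref{tree} are general.  Section \ref{wr} deals with a
subgroup of the wreath product of a free group and a finite group.  In
Section \ref{cen} we obtain a criterion for a wreath recursion to be an
isomorphism.  Section \ref{tree} collects what we need about actions on
rooted trees.  In Section \ref{aut} we associate an automaton to an
arbitrary table and find its relations.  In Section \ref{grp} we enter
those relations into the table and prove Theorems \ref{main1} and
\ref{main2}.

\section{Wreath products}\label{wr}

All actions are on the left, and $[g,h]=ghg^{-1}h^{-1}$.  Let $X$ be a
finite set and $A\subset\Sym(X)$ a permutation group.  For a group $H$, the
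{\em wreath product\/} $H\wr A$ is the semidirect product $A\ltimes H^X$.
Given $x\in X$ and $h\in H$, we denote by $x*h$ the element of $H^X$ with
coordinate $h$ at $x$ and trivial coordinates elsewhere.  Thus
$a(x*h)a^{-1}=a(x)*h$ for $a\in A$.  For $x\ne y$ we let
$$
\de_{xy}(h)=(x*h)(y*h)^{-1}.
$$

Let $\Phi$ be the free group on a finite set $S$, and $\Phi'$ its
commutator subgroup.  We call an element of $\Phi^X$ {\em balanced\/} if the
product of its coordinates lies in $\Phi'$.  The balanced elements form a
subgroup $W_0$, and we let $W=A\ltimes W_0$.  Presentations like the
following one appear in \cite{RTV}.  We give a proof in the range that we
need.

\begin{lemma}\label{wr1}
Assume that $|X|\ge|S|+3$.  Then $W_0$ is generated by the elements
$\de_{xy}(s)$, $s\in S$, with defining relations
$$
\de_{xy}(s)\de_{yz}(s)=\de_{xz}(s)=\de_{yz}(s)\de_{xy}(s),\qquad
[\de_{xy}(s),\de_{zw}(s')]=1,
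$$
where $s,s'\in S$ and $x,y,z,w$ are distinct elements of $X$.
\end{lemma}

\begin{proof}
Let $\Ga$ be the group with this presentation, its generators being written
as $d_{xy}(s)$.  It maps naturally to $W_0$.  Since
$d_{xy}(s)d_{yx}(s)d_{xz}(s)=d_{xz}(s)$, we have
$d_{yx}(s)=d_{xy}(s)^{-1}$.  Consequently, for a fixed $s$ all the
generators $d_{xy}(s)$ commute.

Fix $x\in X$.  An injection $\eta:S\to X\setminus\{x\}$ defines a
homomorphism $\Phi\to\Ga$ by $s\mapsto d_{x\,\eta(s)}(s)$.  Suppose that an
injection $\eta'$ differs from $\eta$ at just one letter $s$.  Passing to
$\eta'$ multiplies the image of $s$ by $d_{\eta(s)\,\eta'(s)}(s)$, which
commutes with the images of all letters.  So the restriction of the
homomorphism to $\Phi'$ does not change.  Any two injections are connected
by such steps.  We obtain a homomorphism $\si_x:\Phi'\to\Ga$ that does not
depend on $\eta$.  The image of $\si_x(h)$ in $W_0$ is $x*h$.

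If $y,z\ne x$, we can choose $\eta$ that avoids $y$ and $z$, so
$d_{yz}(s)$ centralizes $\si_x(\Phi')$.  We can also choose $\eta$ with
$\eta(s)=y$, so $d_{xy}(s)$ normalizes $\si_x(\Phi')$.  Hence the subgroups
$\si_x(\Phi')$ are normal in $\Ga$.  Every element of their product $\Ga_0$
has the form $\prod_x\si_x(h_x)$, and therefore $\Ga_0$ maps isomorphically
onto $(\Phi')^X$.

For $s\ne s'$ and distinct $x,y,z$ we have
$[d_{xy}(s),d_{xz}(s')]=\si_x([s,s'])$.  Together with
$d_{xy}(s')=d_{xz}(s')d_{zy}(s')$, this shows that $\Ga/\Ga_0$ is abelian.
For a fixed $y$ it is generated by the elements $d_{xy}(s)$.  These map to
a basis of the free abelian group $W_0/(\Phi')^X$.  Thus $\Ga\to W_0$ is an
isomorphism.
\end{proof}

\begin{lemma}\label{wr2}
Assume that $|X|\ge3$ and that $A$ is $2$-transitive.  Let $L$ be a normal
subgroup of $W$, and let $N$ be the normal closure in $\Phi$ of a set $J$.
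Suppose that for every $\rho\in J$ there are $x\ne y$ with
$\de_{xy}(\rho)\in L$.  Then $[g,w]\in L$ for all $g\in N^X$ and $w\in W$.
\end{lemma}

\begin{proof}
By $2$-transitivity, $\de_{xy}(\rho)\in L$ for all $\rho\in J$ and all
$x\ne y$.  Hence $L$ contains
$[\de_{xy}(\rho),\de_{xz}(s)]=x*[\rho,s]$, where $x,y,z$ are distinct and
$s\in S$.  Conjugation by $\de_{xy}(s)$ shows that $\{h\mid x*h\in L\}$ is
a normal subgroup of $\Phi$.  Therefore $[N,\Phi]^X\subset L$.  The group
$N/[N,\Phi]$ is central in $\Phi/[N,\Phi]$ and is generated by the image of
$J$.  Let $a$ be the image of $w$ in $A$ and let $g_x$ be the coordinates
of $g$.  Modulo $[N,\Phi]^X$, the commutator $[g,w]$ equals
$\prod_{a(x)\ne x}\de_{x\,a(x)}(g_x)$, and this is a product of elements
$\de_{xy}(\rho)^{\pm1}$ with $\rho\in J$.
\end{proof}

\section{Central extensions}\label{cen}

A group is {\em superperfect\/} if its first and second integral homology
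groups vanish.  We use the following standard facts (see \cite{Br}).  Every
central extension of a superperfect group splits.  An extension of a
superperfect group by a superperfect group is superperfect; in particular,
$K\wr A$ is superperfect whenever $K$ and $A$ are.  In positive degrees,
the homology of a free product is the direct sum of the homologies of the
factors.  A normal subgroup $N$ of a group $F$ gives an exact sequence
\begin{equation}\label{five}
H_2(F)\to H_2(F/N)\to N/[N,F]\to H_1(F)\to H_1(F/N)\to0.
\end{equation}
If $F$ is perfect, the three subgroups lemma yields
\begin{equation}\label{three}
[[N,F],F]=[N,F].
\end{equation}
Finally, the simple group $\GL_n(\bF_2)$ is superperfect for $n\ge5$
(see \cite{St}).

\begin{lemma}\label{cen1}
Let $F$ be a group generated by a set $S$, with $H_2(F)=0$ and $H_1(F)$
free abelian.  Let $R_0\subset F$ map bijectively onto a basis of $H_1(F)$,
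and let $R\subset F$ be arbitrary.  Then the quotient of $F$ by the normal
closure of $R_0\cup\{[\rho,s]\mid\rho\in R,\ s\in S\}$ is superperfect.
\end{lemma}

\begin{proof}
If $N$ is the normal closure of $R_0$, the map $N/[N,F]\to H_1(F)$ is
bijective.  By \eqref{five}, the group $F_1=F/N$ is superperfect.  The
quotient in question is $F_1/N_2$, where $N_2=[N_1,F_1]$ and $N_1$ is the
normal closure of $R$ in $F_1$.  By \eqref{three} we have $N_2=[N_2,F_1]$.
It remains to apply \eqref{five} once more.
\end{proof}

\begin{proposition}\label{cen2}
Let $A\subset\Sym(X)$ be transitive and superperfect, let $K$ be a
superperfect group, and let $\psi_K:K\to K\wr A$ be a homomorphism.
Suppose that $\psi_K(\om)=x_0*\om$ for some $\om\in K$ and $x_0\in X$.  Let
$G$ be the quotient of $K$ by the normal closure of $\om$.  If the induced
homomorphism $\psi_G:G\to G\wr A$ is onto and has central kernel, then it
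is an isomorphism.
\end{proposition}

\begin{proof}
The group $K\wr A$ is superperfect.  Hence the natural map
$K\wr A\to G\wr A$ lifts through the central extension $\psi_G$ to a
homomorphism $\phi:K\wr A\to G$.  The map $\phi\psi_K$ and the quotient map
$K\to G$ have the same composition with $\psi_G$, so they differ by a
homomorphism into the center of $G$.  As $K$ is perfect, they coincide.  In
particular, $\phi(x_0*\om)=1$.  The normal closure of $x_0*\om$ is the
kernel of $K\wr A\to G\wr A$.  Therefore $\phi$ descends to a homomorphism
$G\wr A\to G$, which is a left inverse of $\psi_G$.
\end{proof}

\section{Actions on rooted trees}\label{tree}

The set $X^*$ of finite words over $X$ is a rooted tree whose $n$th level
is $X^n$.  A homomorphism $\psi:G\to G\wr A$ is called a {\em wreath
recursion}.  If $\psi(g)=a\prod_x x*g_x$, we write $g(x)=a(x)$ and
$g|_x=g_x$.  Then $(gh)|_x=g|_{h(x)}\,h|_x$, and the rule
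$g(xw)=g(x)\,g|_x(w)$ defines an action of $G$ on $X^*$.  The {\em
section\/} $g|_w$ at a word $w$ is defined by iteration.  A group acting
faithfully in this way is {\em generated by a finite automaton\/} if it has
a finite generating set closed under taking sections.  It is {\em
contracting\/} if there is a finite subset of $G$ that contains, for each
$g\in G$, the sections of $g$ at all sufficiently long words.  An infinite
group is {\em just-infinite\/} if all its proper quotients are finite.

\begin{lemma}\label{tree1}
Suppose that $|X|\ge2$, $A$ is transitive, $G$ is perfect,
$\psi:G\to G\wr A$ is an isomorphism, and the action on $X^*$ is faithful.
Then $G$ is a branch group, and every nontrivial normal subgroup contains
the stabilizer of a level.  In particular, $G$ is just-infinite.
\end{lemma}

\begin{proof}
Iterating $\psi$, we see that $G$ is transitive on $X^n$.  We also see that
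the stabilizer of this level is the direct product of copies $v*G$ of $G$,
where $v\in X^n$ and $v*G$ is supported below $v$.  So $G$ is a branch
group.  Let a normal subgroup $N$ contain an element $g$ that moves a
vertex $v\in X^n$.  For $f,f'\in v*G$ we have $[[g,f],f']=[f^{-1},f']$.
Since $G$ is perfect, $N$ contains $v*G$, and hence the stabilizer of $X^n$.
\end{proof}

\begin{lemma}\label{tree2}
Suppose that $G$ is finitely presented, $\psi:G\to G\wr A$ is an
isomorphism, and the action on $X^*$ is faithful.  Let $T$ be a finite
symmetric generating set of $G$ closed under taking sections, and let
$\ell$ be the word length.  Assume there is $C\ge1$ such that
$\ell(g|_x)<C$ whenever $\ell(g)=C$ and $x\in X$.  Then $G$ is contracting
and its Dehn function is bounded by a polynomial.
\end{lemma}

\begin{proof}
Take a word of length $n\ge C$ over $T$ and cut it into blocks of length
$C$ and a remainder.  The section of a block at any letter can be replaced
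by a word of length less than $C$.  Thus $O(n)$ applications of relations
turn a first level section of the word into a word of length at most
$n-\lfloor n/C\rfloor\le\lambda n$, where $\lambda=1-1/(2C)$.  It follows
that all sufficiently deep sections of any element have length less than
$C$.  So $G$ is contracting.

Identify $G$ with $G\wr A$, and fix words representing the elements of $A$
and the elements $x*t$, $t\in T$.  Given a word $w$ of length $n$ that is
trivial in $G$, replace each letter by its wreath recursion and collect the
terms.  After $O(n^2)$ applications of finitely many relations we reach
$\prod_x x*w_x$, where the words $w_x$ are the sections of $w$.  The area
of $x*w_x$ is at most a constant times the sum of $n$ and the area of
$w_x$.  Hence the Dehn function satisfies
$f(n)\le c\,f(\lambda n)+cn^2$ for some constant $c$, which implies a
polynomial bound.
\end{proof}

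A finite automaton is {\em bounded\/} if for each of its states the number
of nontrivial sections on the $n$th level is bounded in $n$.  Let $Y$ be a
finite alphabet with a distinguished letter $o$.  The {\em mother group\/}
$\cM(Y)$ is generated by two finite groups of automorphisms of $Y^*$.  The
{\em rooted\/} generators permute the first letter and have trivial
sections.  The {\em directed\/} generators are the automorphisms $g$ such
that $g(o)=o$, $g|_o=g$, and $g|_y$ is rooted for every letter $y\ne o$.

\begin{proposition}[{\cite[Theorem 3.3]{BKN}}]\label{tree3}
Any group generated by a bounded automaton embeds into $\cM(Y)\wr\Sym(Y)$
for some finite alphabet $Y$.
\end{proposition}

For the Grigorchuk group this can be seen directly.  Take $Y=\{0,1\}^3$ and
$o=111$.  Then the standard generator $a$ is rooted, while $b,c,d$ are
directed.

\section{The automaton of a table}\label{aut}

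Fix an integer $m\ge5$ and an even integer $C\ge4$.  For a positive integer
$q$ let $r=2q+4(2C+231)$, and let $S$ be the set of symbols
$$
\al_1,\dots,\al_r,\qquad \be_1,\dots,\be_r,\qquad \ga_1,\dots,\ga_4,
\qquad u,\qquad p_1,\dots,p_C.
$$
As $|S|$ is linear in $q$, we can fix $q$ so that $q^2\ge2|S|$.  Let $\Phi$
be the free group on $S$.  We enumerate the set $S^\pm=S\cup S^{-1}$ as
$s_i$, where $i\in\bZ/2|S|\bZ$.

A {\em table\/} is a nonempty finite family $\Pi$ of words
$\pi=\pi_C\dots\pi_2\pi_1$, with $\pi_j\in S^\pm\cup\{1\}$, that has the
following property: for all $j$ and all $s\in S$, the equalities $\pi_j=s$
and $\pi_j=s^{-1}$ hold for equally many $\pi\in\Pi$.  Repetitions are
allowed.  In this section $\Pi$ is an arbitrary table, and $M=|\Pi|$.

\medskip

First we define the alphabet.  Let $\La$ be the set of nonzero vectors in
the $\bF_2$-space with basis $o,y_1,\dots,y_m$, and let $\La'\subset\La$ be
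the set of nonzero vectors in the span of $y_1,\dots,y_m$.  The group
$B=\GL_m(\bF_2)$ acts linearly on $\La$, fixing $o$ and preserving $\La'$.
It is generated by four involutions $b_1,\dots,b_4$: a transvection, and
three involutions that generate the permutations of $y_1,\dots,y_m$.

Let $Q=S^\pm\times\bZ/M\bZ$.  Let $Q'$ be a copy of $Q$, and let $\La_+$
and $\La_-$ be two copies of $\La$.  The copies of $o$ and $y_1$ are
denoted $o_\pm$ and $y_\pm$.  Form the disjoint union
$$
E=\{e_1,e_2,e_3,e_4\}\sqcup\La_+\sqcup\La_-\sqcup Q\sqcup Q'
\sqcup(\Pi\times\bZ/C\bZ).
$$
The alphabet $X$ is the set of nonzero vectors of the $\bF_2$-space with
basis $E$, and $A$ is the group of all linear automorphisms of this space.
The group $A$ is simple and superperfect, and it is $2$-transitive on $X$.
It contains $\Sym(E)$.  If $\si$ is a permutation of $\La$, we denote by
$\tilde\si\in\Sym(E)$ the permutation that acts as $\si$ on both copies of
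$\La$ and fixes the rest of $E$.  Let $X_4$ be the set of $15$ nonzero
vectors in the span of $e_1,\dots,e_4$.

Consider the following balanced elements of $\Phi^X$:
$$
U=\prod_{(s,i)\in Q}(s,i)*s,\qquad
P_j=\prod_{\pi\in\Pi}(\pi,j)*\pi_j\quad(1\le j\le C).
$$

\begin{lemma}\label{aut1}
There exist $f_1,f_2,g_j,h_j\in\Sym(E)$ such that
$$
U\cdot f_1Uf_1^{-1}=f_2Uf_2^{-1},\qquad
P_j=g_jUg_j^{-1}\cdot h_jU^{-1}h_j^{-1}\quad(1\le j\le C).
$$
\end{lemma}

\begin{proof}
The element $U$ is the product of the elements $\de_{xy}(s)$ with $s\in S$,
$x=(s,i)$ and $y=(s^{-1},i)$.  Let $x'\in Q'$ be the copy of $x$.  Choose
$f_1$ that takes each such pair $(x,y)$ to $(y,x')$, and $f_2$ that takes
it to $(x,x')$.  This gives the first identity.

By the definition of a table, $P_j$ is a product of at most $M$ factors
$\de_{xy}(s)$, $s\in S$, with disjoint supports in $\Pi\times\bZ/C\bZ$.  To
each factor assign a point $z=(s,i)\in Q$, using different points for
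different factors.  Let $g_j$ be the product of the transpositions $(z\ x)$
and let $h_j$ be the product of the transpositions $(z\ y)$.  The
coordinates of $U$ at the unassigned points cancel, and the second identity
follows.
\end{proof}

Next we list $2C+231$ elements of $A$, to be called {\em constants}.
\begin{itemize}
\item[(a)]
Five permutations of $E$: the involution $\nu$ that exchanges each point of
$Q$ with its copy in $Q'$; the shift $\mu:(s,i)\mapsto(s,i+1)$ of $Q$; the
rotation $\kappa:(\pi,j)\mapsto(\pi,j+1)$; and the transpositions $t$ and
$t'$ that exchange $(s_0,0)\in Q$ with $e_1$ and with $e_2$, respectively.
\item[(b)]
The four permutations $\tilde b_1,\dots,\tilde b_4$.
\item[(c)]
Five generators of the subgroup of $A$ that fixes $e_1$ and $e_2$.  One can
take two generators of $\Sym(E\setminus\{e_1,e_2\})$ and the elementary
transvections $e_3\mapsto e_3+e_i$ for $i=1,2,4$.
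\item[(d)]
Two generators of $\Sym(E\setminus Q)$, and the elementary transvection
$e_1\mapsto e_1+e_2$.
\item[(e)]
Elements $a_{xy}$ that take $(e_1,e_2)$ to $(x,y)$.  Here $(x,y)$ runs over
the $210$ ordered pairs of distinct elements of $X_4$ and the two pairs
$(o_+,o_-)$ and $(y_+,y_-)$.
\item[(f)]
The $2C+2$ permutations from Lemma \ref{aut1}.
\end{itemize}

Any square matrix of determinant $\pm1$ over a field is a product of at
most four involutions \cite{GHR}.  We reserve four of the letters $\al_j$
for each constant.  To these letters we assign values $a_j\in A$, with
$a_j^2=1$, whose product is that constant.  Inside a word over $S$, the
name of a constant stands for its reserved word of length four.

The remaining $2q$ letters $\al_j$ are assigned the reflections
$(s_i,k)\mapsto(s_{l-i},k)$ of $Q$, where $l=0,1,\dots,q-1$ and
$l=0,-q,\dots,-(q-1)q$.  Since $q^2\ge2|S|$, every translation of the index
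$i$ is a product of two of these reflections.  For each $s\in S^\pm$ fix a
word $\tau_s$ of length two that represents the translation taking $s_0$ to
$s$.  Then the words
$$
t_s=\tau_s\,t\,\tau_s^{-1},\qquad t'_s=\tau_s\,t'\,\tau_s^{-1}
$$
represent the transpositions that exchange $(s,0)$ with $e_1$ and with
$e_2$.

The transpositions $t_s$, the shift $\mu$ and the group
$\Sym(E\setminus Q)$ generate $\Sym(E)$.  Hence
\begin{equation}\label{gen}
\mbox{$A$ is generated by the $t_s$, by $\mu$, and by the constants (d).}
\end{equation}
In particular, $a_1,\dots,a_r$ generate $A$.

The automaton is given by the wreath recursion $\psi:\Phi\to\Phi\wr A$,
$$
\left\{
\begin{array}{l}
\psi(\al_j)=a_j,\\[1mm]
\psi(\be_j)=\de_{o_+o_-}(\be_j)\,\de_{y_+y_-}(\al_j),\\[1mm]
\psi(\ga_i)=\tilde b_i\,\de_{o_+o_-}(\ga_i),\\[1mm]
\psi(u)=\nu U,\\[1mm]
\psi(p_j)=\kappa P_j.
\end{array}
\right.
$$
It takes values in the group $W$ of Section \ref{wr}.  Let
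$\om=p_C\dots p_2p_1$.  When $\om$ is applied to the letter $(\pi,i)$, the
factor $p_j$ acts at $(\pi,i+j-1)$.  Its section there is $\pi_j$ if $i=1$,
and is trivial otherwise.  Since $\kappa^C=1$, we obtain
\begin{equation}\label{omega}
\psi(\om)=\prod_{\pi\in\Pi}(\pi,1)*\pi.
\end{equation}

Let $D=B\ltimes A^{\La'}$.  This is a finite superperfect group.  It is
generated by the elements $y_1*a_j$ and $b_i$, which we take as the values
of the letters $\be_j$ and $\ga_i$.  The free product
$$
F=A*D*\langle u,p_1,\dots,p_C\rangle,
$$
whose last factor is free, is then a quotient of $\Phi$.  The recursion
$\psi$ descends to $F\to F\wr A$.  Indeed, the letters $\al_j,\be_j,\ga_i$
equal their inverses in $F$.  So on the generators of $D$ the recursion
agrees with the homomorphism that sends $g=b\prod_{y\in\La'}y*g_y$ to the
element with
\begin{equation}\label{Drec}
\mbox{permutation $\tilde b$, section $g$ at $o_\pm$, and section $g_y$ at
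both copies of $y\in\La'$,}
\end{equation}
all other sections being trivial.

\medskip

Now we write down the relations.  For $s\in S$ define the words
$$
v=\nu^{-1}u,\qquad
d(s)=t_svt_s^{-1}\cdot t'_sv^{-1}(t'_s)^{-1},\qquad
d(s^{-1})=d(s)^{-1},
$$
and let $d_{xy}(s)=a_{xy}\,d(s)\,a_{xy}^{-1}$ for the pairs in (e).  These
words involve only $u$ and the letters $\al_j$.  We have
\begin{equation}\label{values}
\psi(v)=U,\qquad \psi(d(s))=\de_{e_1e_2}(s),\qquad
\psi(d_{xy}(s))=\de_{xy}(s).
\end{equation}
By Lemma \ref{wr1}, it follows that $\psi(\Phi)=W$.  In the following list
$s,s'\in S$ unless stated otherwise, and $x,y,z,w$ are distinct elements of
$X_4$.
\begin{itemize}
\item[(R1)] $[a,d(s)]=1$ for the constants $a$ in (c).
\item[(R2)] $d_{xy}(s)d_{yz}(s)=d_{xz}(s)=d_{yz}(s)d_{xy}(s)$.
\item[(R3)] $[d_{xy}(s),d_{zw}(s')]=1$.
\item[(R4)] $[t_s,v]=t'_s\,d(s)\,(t'_s)^{-1}$ for $s\in S^\pm$.
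\item[(R5)] $[d(s),v]=1$, and $[a,v]=1$ for $a=\mu$ and for the constants
$a$ in (d).
\item[(R6)] $v\cdot f_1vf_1^{-1}=f_2vf_2^{-1}$.
\item[(R7)] $p_j=\kappa\cdot g_jvg_j^{-1}\cdot h_jv^{-1}h_j^{-1}$.
\item[(R8)] $\be_j=d_{o_+o_-}(\be_j)\,d_{y_+y_-}(\al_j)$ and
$\ga_i=\tilde b_i\,d_{o_+o_-}(\ga_i)$.
\end{itemize}
Let $R$ be the finite set of words $w_1^{-1}w_2$, where $w_1=w_2$ runs over
these relations.

\begin{lemma}\label{aut2}
(i) $\psi(\rho)=1$ for all $\rho\in R$.

(ii) As a set of words over $S$, the set $R$ does not depend on the table
$\Pi$.

(iii) The lengths of the words in $R$ are at most $\ell_0$, where $\ell_0$
is an absolute constant, independent of $m$, $C$, $q$ and $\Pi$.
\end{lemma}

\begin{proof}
Statement (i) follows from \eqref{values}, Lemma \ref{aut1} and the
definition of $\psi$.  For instance, both sides of (R4) are mapped to
$\de_{e_1\,(s,0)}(s)$.  In (R5), the shift $\mu$ permutes equal coordinates
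of $U$, while the constants (d) fix $Q$ pointwise.

The table affects the values $a_j$.  It affects neither the reserved words,
nor the words $\tau_s$, nor the ranges of the indices in (R1)--(R8).  This
proves (ii).  Each relation is composed of a bounded number of letters,
constants and words $\tau_s$, which proves (iii).
\end{proof}

Although the elements $U$ and $P_j$ may have arbitrarily large supports,
these short relations describe them completely.

\begin{lemma}\label{aut3}
Let $\overline F$ be the quotient of $F$ by the normal closure of $R$.
There is a homomorphism $\theta:W\to\overline F$ such that $\theta\psi$ is
the quotient map $\Phi\to\overline F$.
\end{lemma}

\begin{proof}
We compute in $\overline F$, which receives a homomorphism from $A$.  Given
distinct $x,y\in X$, choose $a\in A$ that takes $(e_1,e_2)$ to $(x,y)$.  By
(R1), the element $d_{xy}(s)=a\,d(s)\,a^{-1}$ does not depend on the
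choice.  Conjugation by $A$ permutes these elements according to the action
on $X$.  Any four elements of $X$ can be moved into $X_4$ by an element of
$A$.  Hence (R2) and (R3) hold for all distinct $x,y,z,w\in X$.  By Lemma
\ref{wr1}, there is a homomorphism $\theta:W\to\overline F$ with
$\theta(a)=a$ for $a\in A$ and $\theta(\de_{xy}(s))=d_{xy}(s)$.

Write $v=\theta(U)\zeta$.  Let $a$ be one of the generators of $A$ listed
in \eqref{gen}.  The relations (R4) and (R5) say that
$[a,v]=\theta([a,U])=[a,\theta(U)]$, which means that $a$ commutes with
$\zeta$.  Thus $\zeta$ commutes with $A$.  It also commutes with every
$d(s)$, because $v$ and $\theta(U)$ both do.  So $\zeta$ centralizes
$\theta(W)$.  Comparing (R6) with the first identity of Lemma \ref{aut1},
we now get $\zeta^2=\zeta$.  Hence $\zeta=1$.

We have shown that $\theta\psi$ agrees with the quotient map on $u$ and on
the letters $\al_j$.  The relations (R7) and (R8) express all other letters
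through these, and they are respected by both maps.
\end{proof}

\section{The finitely presented group}\label{grp}

We keep an arbitrary $m\ge5$ and fix an even integer $C\ge2\ell_0+2$.  Then
we choose $q$, which determines $S$ and, by Lemma \ref{aut2}, the set of
words $R$.  Let $R_0\subset R$ consist of the $C+1$ words that come from
(R6) and (R7), and let
$$
\Si=R_0\cup\{[\rho,s]\mid\rho\in R,\ s\in S\}.
$$
The words in $\Si$ have length at most $C$.  No table has been used so far.

\begin{lemma}\label{grp1}
There exists a table $\Pi$ with the following properties.  Every word of
$\Si$ is an entry, after padding with the symbol $1$.  One entry is $\om$.
Each of the other entries is equal in $\Phi$ to a word of $\Si$, to the
inverse of such a word, to some $\al_j^{-2}$, or to $1$.
\end{lemma}

\begin{proof}
Start with $\om$, all words of $\Si$, their inverses, and one extra copy of
each of the $C$ words that come from (R7).  The $j$th of these has exponent
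sum $-1$ in $p_j$, exponent sum $1$ in each of the four letters reserved
for $\kappa$, and exponent sum $0$ in all other letters.  For each of those
four letters $\al_i$, add $C/2$ copies of $\al_i^{-2}$.  Now every letter
has total exponent sum zero in the family.  Pad all words to length $C$.

For every word $\pi$ obtained so far and every $j\ne1$, add the freely
trivial word that has $\pi_j^{-1}$ in place $j$, has $\pi_j$ in place $1$,
and has $1$ elsewhere.  In the enlarged family every letter has exponent
sum zero in each place $j\ne1$.  The total sums are still zero, so the same
holds in place $1$.
\end{proof}

Apply the construction of Section \ref{aut} to this table.  Let $K$ be the
quotient of $F$ by the normal closure of $\Si$, and let $G$ be the quotient
of $K$ by the normal closure of $\om$.  Thus
$$
G=\langle\, A,\ D,\ u,\ p_1,\dots,p_C \mid \Si,\ \om\,\rangle.
$$
The groups $A$ and $D$ are finite, so $G$ is finitely presented.

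\begin{proposition}\label{grp2}
The group $G$ is perfect, and $\psi$ induces an isomorphism
$\psi_G:G\to G\wr A$.
\end{proposition}

\begin{proof}
We have $H_2(F)=0$, and $H_1(F)$ is free abelian with basis
$u,p_1,\dots,p_C$.  The words of $R_0$ represent the negatives of these
basis elements.  By Lemma \ref{cen1}, the group $K$ is superperfect.  In
particular, $G$ is perfect.

By Lemma \ref{aut2}(i), $\psi$ induces a homomorphism $\psi_K:K\to K\wr A$.
All entries of $\Pi$ other than $\om$ are trivial in $K$.  Hence
\eqref{omega} gives $\psi_K(\om)=x_0*\om$, where $x_0=(\om,1)$, and so
$\psi_G$ is defined.  It is onto, because $\psi(\Phi)=W$ contains $A$ and
$(\Phi')^X$, and $\Phi'$ maps onto $G$.  In view of Proposition \ref{cen2},
it remains to show that the kernel of $\psi_G$ lies in the center $Z$ of
$G$.

The words of $R$ are central in $G$, so $G/Z$ is a quotient of
$\overline F$.  By Lemma \ref{aut3}, there is a homomorphism
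$\bar\theta:W\to G/Z$ such that $\bar\theta\psi$ is the quotient map.  Let
$L$ be the kernel of $\bar\theta$, and let $N$ be the kernel of
$\Phi\to G$.  Then $\psi(N)\subset L$.  The group $N$ is the normal closure
of words $\rho$ of three kinds.  For each kind we indicate a word
$\rho'\in N$ that has $\rho$ as a section.
\begin{itemize}
\item
If $\rho\in\Si\cup\{\om\}$, take $\rho'=\om$.  By \eqref{omega}, its
section at $(\rho,1)$ is $\rho$.
\item
If $\rho$ is a relator of $D$ in the letters $\be_j$ and $\ga_i$, take
$\rho'=\rho$.  Its section at $o_+$ is $\rho$.
\item
If $\rho$ is a relator of $A$ in the letters $\al_j$, obtain $\rho'$ by
replacing each $\al_j$ with $\be_j$.  This is a relator of $D$, and its
section at $y_+$ is $\rho$.
\end{itemize}
In each case $g=\psi(\rho')$ lies in $L\cap\Phi^X$, is supported in
$E\setminus\{e_1\}$, and has coordinate $\rho$ at some point
$x\in E\setminus\{e_1\}$.  The commutator of $g$ with the transposition
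$(x\ e_1)$ equals $\de_{xe_1}(\rho)$, which therefore belongs to $L$.  So
Lemma \ref{wr2} applies.

Suppose that $w\in\Phi$ represents an element of $\ker\psi_G$.  Then
$\psi(w)\in N^X$.  By Lemma \ref{wr2}, $\psi([w,w'])\in L$ for all
$w'\in\Phi$, that is, $[w,w']$ represents an element of $Z$.  Thus
$[[\ker\psi_G,G],G]=1$.  By \eqref{three}, the kernel is central.
\end{proof}

The recursion $\psi_G$ defines an action of $G$ on $X^*$.  Let
$T\subset G$ consist of the images of $A$ and $D$ and the elements
$u^{\pm1}$ and $p_j^{\pm1}$.  This generating set is closed under taking
sections.  Hence its word length $\ell$ satisfies $\ell(g|_x)\le\ell(g)$.

\begin{lemma}\label{grp3}
Suppose that $g\ne1$ and $\ell(g|_x)=\ell(g)$ for some $x\in X$.  Then
$\ell(g)<C$.  If, moreover, $g(x)=x$, then $g$ lies in the image of $D$.
\end{lemma}

\begin{proof}
Write $g$ as a shortest word over $T$, and apply its letters to $x$ one
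after another.  Every letter must have a nontrivial section at the point
where it is applied.  A nontrivial section is possible only for the
following moves:
\begin{itemize}
\item an element of $D$ moves a point within $\La_+\cup\La_-$ or fixes it;
\item $u$ moves a point from $Q$ to $Q'$, or $u^{-1}$ moves it back;
\item $p_j$ moves $(\pi,j)$ to $(\pi,j+1)$, or $p_j^{-1}$ moves it back.
\end{itemize}
The three kinds of moves take place in disjoint parts of $X$, so all our
moves are of one kind.  If they are of the first kind, then $g$ lies in the
image of $D$ and $\ell(g)=1$.  If they are of the second kind, consecutive
letters would cancel.  So $g=u^{\pm1}$ and $g(x)\ne x$.

Finally, suppose the moves are of the third kind.  They trace a path in a
cycle $\{\pi\}\times\bZ/C\bZ$.  The path does not backtrack, since the word
is reduced.  Any $C$ consecutive letters would form a cyclic permutation of
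$\om^{\pm1}$, which is trivial in $G$.  Hence $0<\ell(g)<C$, and the path
is not closed.
\end{proof}

\begin{lemma}\label{grp4}
The action of $G$ on $X^*$ is faithful.
\end{lemma}

\begin{proof}
Assume the contrary, and let $g\ne1$ be a shortest element that acts
trivially.  Since $\psi_G$ is injective, $g|_x\ne1$ for some $x\in X$.
This section also acts trivially, so $\ell(g|_x)=\ell(g)$.  By Lemma
\ref{grp3}, $g$ lies in the image of $D$.  But \eqref{Drec} shows that $D$
acts faithfully on $X^2$, a contradiction.
\end{proof}

\begin{lemma}\label{grp5}
If $|Y|\le m+1$, then $\cM(Y)\wr\Sym(Y)$ embeds into $G$.
\end{lemma}

\begin{proof}
Identify $Y$ with a subset of $\{o,y_1,\dots,y_m\}$, the distinguished
letter being $o$.  A permutation $\si$ of $Y$ extends linearly to $\La$,
fixing the other basis vectors.  This gives an embedding
$\si\mapsto\tilde\si$ of $\Sym(Y)$ into $A$, which we use to translate the
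rooted generators of $\cM(Y)$ into elements of $G$.  Consider a directed
generator with permutation $\si$ and with rooted sections $\si_y$,
$y\ne o$.  We translate it into $\si\prod_y y*\tilde\si_y\in D$.

Let $w$ be a word in the generators of $\cM(Y)$, and let $\tilde w$ be its
translation.  If $w$ acts on $Y$ as $\si$, then $\tilde w$ acts on $X$ as
$\tilde\si$.  By \eqref{Drec}, the section of $\tilde w$ at either copy of
a letter $y\in Y$ is the translation of $w|_y$.  All other sections at
letters of $X$ are trivial.  By induction on $n$, the word $\tilde w$ acts
trivially on $X^n$ if and only if $w$ acts trivially on $Y^n$.  In view of
Lemma \ref{grp4}, $\cM(Y)$ embeds into $G$.  Using the coordinates in one
copy of $Y$, we then embed $\cM(Y)\wr\Sym(Y)$ into $G\wr A\cong G$.
\end{proof}

Both theorems now follow.

\begin{proofof}{Theorem \ref{main1}}
The group $G$ is finitely presented by construction.  By Lemma \ref{grp4},
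it is a group of automorphisms of $X^*$, generated by the finite automaton
$T$.  Proposition \ref{grp2} and Lemma \ref{tree1} give (ii).  By Lemma
\ref{grp3}, the hypothesis of Lemma \ref{tree2} is satisfied.  So $G$ is
contracting and its Dehn function is bounded by a polynomial.  A
contracting group has no nonabelian free subgroups \cite{N2}, and the
Schreier graphs of its orbits on the boundary have polynomial growth
\cite[Section 2.13]{N1}.
\end{proofof}

\begin{proofof}{Theorem \ref{main2}}
By Proposition \ref{tree3}, the given group embeds into
$\cM(Y)\wr\Sym(Y)$ for some $Y$.  Construct $G$ with $m\ge\max(5,|Y|-1)$
and apply Lemma \ref{grp5}.  The group $G$ is residually finite because it
acts faithfully on a locally finite rooted tree.
\end{proofof}

\end{document}
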